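\documentclass{amsart}
\usepackage{amssymb,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Lipschitz free boundaries in the Stefan problem]
{Lipschitz free boundaries in the Stefan problem\\ without nondegeneracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Lipschitz free boundary in the planar two-phase Stefan
problem can remain singular for a positive time, on a set of dimension
arbitrarily close to one. We also show that in $\R^n$ a Lipschitz free
boundary with spatial slope less than $1/\sqrt{n-1}$ is regular, with no
nondegeneracy assumption. This constant is optimal if one phase is allowed
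to vanish. The proofs use barriers and a De Giorgi iteration for the slope.
\end{abstract}
\maketitle

\section{Introduction}

Let $n\ge2$, set $m:=n-1$, and write $X=(x,y)\in\R^m\times\R$. We study the
Stefan problem in its weak form
\begin{equation}\label{S}
\p_t(u+\chi)=\Delta u,\qquad \one_{\{u>0\}}\le\chi\le\one_{\{u\ge0\}},
\end{equation}
where $u$ is bounded and $\nabla u\in L^2_{loc}$. We say that a solution has
a \emph{Lipschitz free boundary} if $u$ is continuous and there is a function
$f$, Lipschitz in $(x,t)$, such that
$$\{u>0\}=\{y>f(x,t)\},\qquad \chi=\one_{\{y>f(x,t)\}},$$
and either $u<0$ everywhere below the graph (the \emph{two-phase} case) or
$u\equiv0$ there (the \emph{one-phase} case).

A set $K\subset\R$ is \emph{porous} if, for some $p_0>0$, every bounded
interval $J$ contains an interval of length $p_0|J|$ which misses $K$. Our
first result says that in the plane a Lipschitz free boundary between two
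active phases need not be $C^1$.

\begin{thm}\label{T1}
Let $K\subset\R$ be nonempty, compact and porous. There exist $T>0$ and a
two-phase solution of \eqref{S} in $\R^2\times(0,T)$, with Lipschitz free
boundary, such that for all $t\in(0,T)$ the function $f(\cdot,t)$ has neither
a left nor a right derivative at any point of $K$.
\end{thm}

Self-similar Cantor sets are porous, so the dimension of $K$ can be any number
less than one. The Lipschitz constant in these examples is large. Our second
result shows that it cannot be small, in any dimension.

\begin{thm}\label{T2}
Let $u$ be a one-phase or two-phase solution of \eqref{S} near the origin of
$\R^n\times\R$, with Lipschitz free boundary and $f(0,0)=0$. Suppose that
$|\nabla_xf|\le L$, where
\begin{equation}\label{slope}
L<\frac1{\sqrt{n-1}}.
\end{equation}
Then, near the origin, $f$ is $C^{1,\gamma}$ in $(x,t)$ for some $\gamma>0$,
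and in each phase $\nabla u$ is H\"older continuous up to the free boundary
and does not vanish.

For every $L>1/\sqrt{n-1}$ the conclusion fails for some one-phase solution.
\end{thm}

In \eqref{S}, $u$ is the temperature of a substance which melts at $u=0$,
$\chi$ is the liquid fraction, and $h:=u+\chi$ is the enthalpy. The interface
advances into the solid with normal speed $|\nabla u^+|-|\nabla u^-|$. It can
only be smoothed by moving, and so its regularity is in question at the points
where both heat fluxes vanish.

The theory of Lipschitz free boundaries for this problem is due to
Athanasopoulos, Caffarelli and Salsa \cite{ACS1,ACS2}; see also \cite{CS}.
They proved that such a free boundary is $C^1$ under the \emph{nondegeneracy}
condition that the averages of $|u|$ at scale $r$ around its points are at
least $cr$. Koch \cite{K} showed that it is then smooth. The same authors gave
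examples of persistent corners, with one phase for $n=2$ and with two phases
for $n\ge3$. A corner cannot serve as a two-phase example in the plane,
because one of the phases would fill an angle larger than $\pi$ and would have
unbounded flux. To our knowledge the planar two-phase case has remained
undecided since \cite{ACS2}, and Theorem \ref{T1} settles it. Theorem \ref{T2}
removes the nondegeneracy condition from the result of \cite{ACS2}, for
equation \eqref{S}, in the range \eqref{slope}.

The role of acute corners in waiting time phenomena goes back to King, Lacey
and V\'azquez \cite{KLV}; see also \cite{AK}. The results closest to Theorem
\ref{T2} are those of Choi, Jerison and Kim \cite{CJK} on the Hele-Shaw flow,
and of Choi and Kim \cite{CK1,CK2} on the one-phase and two-phase Stefan
problems. They prove regularization for initial value problems in which the
initial interface has Lipschitz constant below a dimensional constant, under
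further hypotheses on the data. The principle that subquadratic growth rules
out waiting comes from these works. Theorem \ref{T2} is instead an interior
statement. It assumes Lipschitz continuity in time, as \cite{ACS2} does, and
reaches the critical slope in every dimension. For flat nondegenerate free
boundaries we refer to \cite{ACS3,DFS,FGJ}.

We do not treat the endpoint $L=1/\sqrt{n-1}$, and we do not know the optimal
constant in the class of solutions with two active phases.

To prove Theorem \ref{T1} we place long teeth of both phases on either side of
each point of $K$, at every scale. Each phase is then confined to a narrow
channel, which forces it to decay quadratically, and a temperature that small
cannot destroy the teeth at the next scale. For Theorem \ref{T2} the two main
ingredients are an energy inequality for the slope of the level sets of $u$
(Lemma \ref{energy}) and a Harnack inequality for the slope of the free
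boundary (Proposition \ref{Harnack}). The iteration behind the latter works in
shrinking layers around the interface, as in Caffarelli and Vasseur \cite{CV}.
Time is measured by a clock which depends on the solution, in the spirit of
DiBenedetto's intrinsic scaling \cite{Di}.

Section~2 contains the barriers and a way of producing solutions with Lipschitz
free boundary. In Section~3 we prove Theorem \ref{T1} and the last assertion
of Theorem \ref{T2}. In Section~4 we study the slope of the level sets of $u$,
and in Section~5 we prove the Harnack inequality and complete the proof of
Theorem \ref{T2}.

\section{Basic tools}

Balls in $\R^m$ are denoted by $B_r$ and balls in $\R^n$ by $\B_r$. We use the
following standard facts about \eqref{S}; see \cite{F,CE,C}. For bounded
initial enthalpy the Cauchy problem has a unique bounded solution, and $u$ is
continuous for $t>0$. Weak subsolutions and supersolutions obey the comparison
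principle, in $\R^n$ and in bounded cylinders. Any two solutions satisfy the
local form of the $L^1$ contraction principle,
\begin{equation}\label{Kato}
\p_t(h_1-h_2)^+\le\Delta(u_1-u_2)^+\quad\text{in the sense of distributions.}
\end{equation}
Notice also that $u^+$ and $u^-$ are subcaloric, since $u$ is continuous and
is caloric where it does not vanish.

\subsection{Two barriers}
Here $n=2$. The first lemma says that a small temperature needs a long time to
melt a disc.

\begin{lem}\label{disc}
Let $u$ solve \eqref{S}. Suppose that $h(\cdot,0)\le0$ in $\B_\rho(Y)$ and
$u\le M$ in $\overline{\B_\rho(Y)}\times[0,T]$, where $0<MT\le\rho^2/25$. Then
$u(Y,t)\le0$ for $t\in[0,T]$.
\end{lem}

\begin{proof}
Let $R(t)^2:=\rho^2/4-4Mt$, so that $\rho/4\le R\le\rho/2$, and let
$$b:=2M\log^+\frac{|X-Y|}{R(t)}.$$
Both $\Delta b$ and $\p_t\one_{\{b>0\}}$ equal $2M/R$ times the length measure
on $\p\B_{R}(Y)$, and $b_t\ge0$. Thus $b$ is a supersolution. Since $b\ge M$
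on $\p\B_\rho(Y)$, we get $u\le b$.
\end{proof}

The symmetry $(u,\chi)\mapsto(-u,1-\chi)$ gives the analogous statement for
freezing.

\begin{lem}\label{channel}
Let $x_1\in[z-r,z-r/2]$, $x_2\in[z+r/2,z+r]$ and
$Q:=[x_1,x_2]\times[-10r,10r]$. Let $W\le M$ be continuous and subharmonic in
$Q$, with $W=0$ on the vertical sides. Let $w\le M$ be continuous and
subcaloric in $Q\times[0,T]$, with $w=0$ on the vertical sides and
$w(\cdot,0)\le W$. Then $W$ and $w$ are at most $M/40^2$ in $\B_{r/2}(z,0)$.
\end{lem}

\begin{proof}
The harmonic function
$$b:=2M\cos\Big(\frac{x-z}r\Big)\frac{\cosh(y/r)}{\cosh10}$$
is nonnegative in $Q$ and at least $M$ on the horizontal sides. Hence
$W\le b$, and then $w\le b$. In $\B_{r/2}(z,0)$ we have
$b\le5e^{-10}M\le M/40^2$.
\end{proof}

\subsection{Comparison with translates}
Let $f_0:\R^m\to\R$ have Lipschitz constant $L_0$ and be constant outside a
compact set. Let $U$ be the continuous function which vanishes on the graph
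$\Gamma_0$ of $f_0$, is harmonic off $\Gamma_0$, and is such that $U-y$ is
bounded. It is positive above $\Gamma_0$ and negative below.

\begin{prop}\label{exist}
Let $V=U$ or $V=U^+$, and assume that $V$ is Lipschitz in $\R^n$. Then the
solution of \eqref{S} with initial data
$$u_0=\tanh V,\qquad\chi_0=\one_{\{y>f_0\}}$$
is continuous up to $t=0$ and has a Lipschitz free boundary, with
$f(\cdot,0)=f_0$ and $|\nabla_xf|\le L_0$. If $V=U$ it is a two-phase
solution. If $V=U^+$ it is a one-phase solution and $f_t\le0$.
\end{prop}

\begin{proof}
Let $Z=(z,z_n)$ with $z_n\ge L_0|z|$. The maximum principle for bounded
harmonic functions, on each side of $\Gamma_0$, gives $U(\cdot+Z)\ge U$. Hence
$h_0(\cdot+Z)\ge h_0$ and $|\nabla V|\le(1+L_0)V_y$. Since $V$ is Lipschitz,
$\Delta V$ is a measure on $\Gamma_0$ with bounded density, and so
$|\Delta V|\le C\p_y\chi_0$. Moreover
$$\Delta u_0=\tanh''(V)|\nabla V|^2+\Delta V,\qquad|\tanh''|\le2\tanh'.$$
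Therefore $|\Delta u_0|\le\Lambda\,\p_yh_0$ for some $\Lambda$. This means that
$h_0(x,y+\Lambda t)$ is a supersolution and $h_0(x,y-\Lambda t)$ is a
subsolution. By comparison,
$$h(x,y-\Lambda s,t)\le h(x,y,t+s)\le h(x,y+\Lambda s,t),\qquad s\ge0,$$
first for $t=0$ and then for all $t$. Also $h(\cdot+Z,t)\ge h(\cdot,t)$. Thus
$u$ is continuous up to $t=0$, and
$$u(x',y',t')\ge u(x,y,t)\quad\text{if}\quad
y'-y\ge L_0|x'-x|+\Lambda|t'-t|.$$
It follows that $\{u>0\}=\{y>f\}$, with $f$ as in the statement.

Let $V=U$. In the same way $\{u<0\}=\{y<\underline f\}$, where
$\underline f\le f$ is Lipschitz and $\underline f(\cdot,0)=f_0$. We must show
that $\underline f=f$. In the open set $\{y>\underline f\}$ the function
$u=u^+$ is subcaloric, so $\chi_t\ge0$. Take a cylinder contained in this set.
If $u>0$ at one of its points $(Y,s)$, then $\chi=1$ near $Y$ from slightly
before time $s$ up to the top of the cylinder. There $u$ is caloric, and it
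stays positive by the strong maximum principle. Hence $f$ is nonincreasing in
$t$ near any point where $\underline f<f$. Symmetrically, $\underline f$ is
nondecreasing in $t$ there. So $f-\underline f$ vanishes initially and is
locally nonincreasing in $t$ wherever it is positive. It is therefore zero.

If $V=U^+$ then $u\ge0$, and the same argument gives $f_t\le0$ everywhere. A
point below the graph has then been below it at all earlier times. Since
$\chi_t=0$ below the graph, we get $\chi=0$ there.
\end{proof}

\section{Singular free boundaries}

In this section we construct the examples.

\begin{proof}[Proof of Theorem \ref{T1}]
\textit{Step 1: the initial interface.} Decompose $\R\setminus K$ into the
maximal dyadic intervals $I$ with $\operatorname{dist}(I,K)\ge10|I|$. Then
$$10|I|\le\operatorname{dist}(x,K)\le22|I|\quad\text{for }x\in I.$$
Let $z\in K$ and $r\le1$, and let $J$ be one of the intervals
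\begin{equation}\label{J}
[z-r,z-r/2],\qquad[z+r/2,z+r].
\end{equation}
By porosity, the middle third of $J$ contains a point at distance at least
$p_0r/12$ from $K$. The interval $I$ containing this point satisfies
$p_1r\le|I|\le r/10$, with $p_1:=p_0/264$. In particular $I\subset J$.

Fix $\psi\in C_c^\infty(0,1)$ with $\max\psi=1$ and $\min\psi=-1$. Denoting by
$a_I$ the left endpoint of $I$, we set
$$f_0(x):=\frac{20}{p_1}\sum_{|I|\le1}|I|\,\psi\Big(\frac{x-a_I}{|I|}\Big).$$
This function has compact support, vanishes on $K$, and is Lipschitz with some
constant $L_0$. It is smooth off $K$, with
$|f_0''(x)|\le C/\operatorname{dist}(x,K)$. Each of the intervals \eqref{J}
contains a point where $f_0\ge20r$ and a point where $f_0\le-20r$.

Let $x_1,x_2$ be points of the first kind, one in each interval, and let
$c_0:=1/(1+L_0)$. Then
\begin{equation}\label{teeth}
\B_{c_0r}(x_i,y)\ \text{lies below $\Gamma_0$ whenever }|y|\le10r .
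\end{equation}
These discs, and the rectangle $Q$ of Lemma \ref{channel}, are compactly
contained in $\B_{20r}(z,0)$. The points of the second kind have the same
properties, with ``above'' in place of ``below''.

\smallskip
\textit{Step 2: the initial temperature.} Let $M_0\ge1$ be a bound for $|U|$
in the unit neighborhood of $K\times\{0\}$, and let $\rho_k:=40^{-k}$. We claim
that
\begin{equation}\label{decayU}
|U|\le M_0\rho_k^2\quad\text{in }\B_{\rho_k}(z,0),\qquad z\in K,\ k\ge0.
\end{equation}
This is clear for $k=0$. To pass from $k$ to $k+1$, take $r=\rho_k/20$. Apply
Lemma \ref{channel} to $W=U^+$ with the points of the first kind, and to
$W=U^-$ with those of the second kind.

Let $X$ be at distance $\varrho\in(0,1]$ from $K\times\{0\}$. In
$\B_{\varrho/2}(X)$ we have $|U|\le C\varrho^2$ by \eqref{decayU}. The points
of $\Gamma_0$ in this disc satisfy $\operatorname{dist}(x,K)\ge c\varrho$, so
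$|f_0''|\le C/\varrho$ there. The rescaled gradient estimate up to the boundary
gives $|\nabla U(X)|\le C\varrho$. At distance larger than $1$ from
$K\times\{0\}$ we apply the gradient estimate to the bounded function $U-y$.
We conclude that $U$ is Lipschitz. Let $u$ be the two-phase solution given by
Proposition \ref{exist}.

\smallskip
\textit{Step 3: the teeth persist.} Let $T:=c_0^2/(10^4M_0)$. We claim that
\begin{equation}\label{decay}
|u|\le M_0\rho_k^2\quad\text{in }\B_{\rho_k}(z,0)\times[0,T],
\qquad z\in K,\ k\ge0.
\end{equation}
For $k=0$ this holds because $|u|\le1$. Assume it for $k$, and take
$r=\rho_k/20$. Since $M_0\rho_k^2T=(c_0r)^2/25$, Lemma \ref{disc} applies in
all the discs \eqref{teeth}, and gives
\begin{equation}\label{persist}
u(x_i,y,t)\le0\quad\text{for }|y|\le10r,\ t\in[0,T],\ i=1,2.
\end{equation}
Now Lemma \ref{channel}, with $w=u^+$ and $W=U^+$, yields
$u\le M_0\rho_{k+1}^2$ in $\B_{\rho_{k+1}}(z,0)\times[0,T]$. The points of the
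second kind give the lower bound, and \eqref{decay} is proved.

Fix $t\in(0,T)$ and $z\in K$. By \eqref{decay} we have $f(z,t)=0$. By
\eqref{persist} and its counterpart, for every $r=\rho_k/20$ each interval in
\eqref{J} contains a point where $f(\cdot,t)\ge10r$ and a point where
$f(\cdot,t)\le-10r$. So, on either side of $z$, the difference quotients of
$f(\cdot,t)$ have upper limit at least $10$ and lower limit at most $-10$.
\end{proof}

The next example is the classical acute corner \cite{KLV,ACS2}. We include
the argument in order to keep track of the Lipschitz constant.

\begin{prop}\label{corner}
If $L>1/\sqrt m$, there is a one-phase solution with Lipschitz free boundary
such that $|\nabla_xf|\le L$ and $f(\cdot,t)$ is not differentiable at $0$ for
all small $t>0$.
\end{prop}

\begin{proof}
Let $f_0$ be radial and nondecreasing, smooth off the origin, equal to $L|x|$
in $B_1$, constant for large $|x|$, and with Lipschitz constant $L$. Set
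$$P_a:=(y^2-a^2|x|^2)\one_{\{y>a|x|\}}.$$
If $a\ge1/\sqrt m$, then $P_a$ is superharmonic where it is positive. Fix
$a_0\in(1/\sqrt m,L)$. For $M$ large, the maximum principle gives
$U^+\le MP_{a_0}$ in $\B_1$. As in Step 2 above, it follows that $U^+$ is
Lipschitz. Let $u$ be the one-phase solution of Proposition \ref{exist}. Since
$f$ is Lipschitz in $t$, after enlarging $M$ we have $u\le MP_{a_0}$ on
$\p\B_1$ for small $t$.

Let $a'=-2Ma(1+a^2)$, $a(0)=a_0$, and $b:=MP_{a(t)}$. As long as
$a\ge1/\sqrt m$, we have $b_t\ge0\ge\Delta b$ in $\{b>0\}$ and
$b_t=|\nabla b|^2$ on its boundary. Thus $b$ is a supersolution, and $u\le b$
in $\B_1$ for small $t$. Hence $f(x,t)\ge|x|/\sqrt m$ near $x=0$, while
$f(0,t)\le f_0(0)=0$.
\end{proof}

\section{Slope analysis}

From now on $u$ is as in Theorem \ref{T2} and \eqref{slope} holds; in
particular $L<1$. Constants may depend on $n$, $L$ and $u$, but not on the
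point, the time or the scale. We work in a small neighborhood of the origin,
which may shrink finitely many times. In the one-phase case, everything that
concerns the lower side of the graph is to be ignored.

We extend $f(\cdot,t)$ from a small closed ball to $\R^m$ by composing it with
the nearest point projection, and we set $d:=|y-f(x,t)|$. By the results on
caloric functions in Lipschitz domains in \cite{ACS1} (see also
\cite[Chapter 13]{CS}), which require no nondegeneracy, in each phase
\begin{equation}\label{ACS}
|\nabla u|+|u_t|\le Cu_y,\qquad C^{-1}\frac{|u|}d\le u_y\le C\frac{|u|}d.
\end{equation}

For each $t$, let $v(\cdot,t)$ be harmonic in $\R^n$ off the graph of
$f(\cdot,t)$, zero on it, positive above and negative below, with
$v(0,f(0,t)\pm1,t)=\pm1$. It is classical (see \cite[Chapter 11]{CS}) that
$|\nabla v|\le Cv_y$ and that $v_y$ is comparable to $|v|/d$. Moreover, for
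$|x-x'|\le r$ and $0<d\le4r$,
\begin{equation}\label{growth}
c\Big(\frac dr\Big)^\alpha\le
\frac{v(x,f(x,t)\pm d,t)}{v(x',f(x',t)\pm r,t)}\le C\Big(\frac dr\Big)^\beta,
\qquad 0<\beta\le1\le\alpha<2.
\end{equation}
The upper bound is the boundary H\"older estimate. For the lower bound, fix
$L'\in(L,1/\sqrt m)$ and compare $|v|$ with the positive homogeneous harmonic
function of the cone $\{\pm y>L'|x|\}$, with its vertex moved to $(x,f(x,t))$.
The degree $\alpha$ of this function is less than $2$, because the cone is
strictly wider than that of the harmonic polynomial $y^2-|x|^2/m$. This is the
only essential use of \eqref{slope}.

First we compare $u$ with $v$. The functions $u\pm u^{1+\eps}$ below are taken
from \cite{ACS1}.

\begin{lem}\label{compare}
There is $\delta\in(0,1)$ such that, in each phase,
$$C^{-1}\le\frac uv\le C,\qquad
\Big|\frac{\nabla u}{u_y}-\frac{\nabla v}{v_y}\Big|\le Cd^\delta.$$
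\end{lem}

\begin{proof}
We consider the upper phase at a fixed time. Integrating \eqref{ACS} in $y$ we
find $cd^N\le u\le Cd^{1/N}$ for some $N$. With $\eps:=1/(2N)$,
$$|\Delta u|=|u_t|\le Cd\,\frac{|\nabla u|^2}u\le Cu^{2\eps-1}|\nabla u|^2.$$
So, where $u$ is small, $u+u^{1+\eps}$ is subharmonic and $u-u^{1+\eps}$ is
superharmonic. Let $w$ be the harmonic replacement of $u$ in
$\{u>0\}\cap\B_\rho(x,f(x,t))$. For small $\rho$, the maximum principle gives
$$|u-w|\le C\rho^{\eps/N}w.$$
With $\rho$ fixed, the boundary Harnack inequality for $w$ and $v$ proves the
first claim.

Now let $X=(x,f(x,t)+d)$ and $\rho=\sqrt d$. Since $w/v$ is H\"older continuous
up to the boundary at scale $\rho$, there is a constant $\mu$, comparable to
$1$, such that $|u-\mu v|\le Cd^\delta v(X)$ in $\B_{d/4}(X)$. In this ball we
also have $|\Delta(u-\mu v)|\le Cv(X)/d$. By the interior gradient estimate,
$|\nabla u-\mu\nabla v|\le Cd^\delta v_y$ at $X$, and the second claim follows.
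\end{proof}

Fix a unit vector $e\in\R^m$. The slopes in the direction $e$ of the free
boundary, and of the level sets of $u$ and $v$, are
$$g:=\p_ef,\qquad\sigma:=-\frac{u_e}{u_y},\qquad\sigma_*:=-\frac{v_e}{v_y}.$$
The next lemma controls the slope inside the phases by the slope of the free
boundary.

\begin{lem}\label{Poisson}
Fix $t$. For a.e.\ $x$, both $\sigma$ and $\sigma_*$ tend to $g(x,t)$ as
$y\to f(x,t)$. Moreover, there is $p\in(1,\infty)$ such that for all $k\in\R$
and all $X=(x,y)$ off the graph
$$(k-\sigma_*(X))^+\le C\sum_{i\ge0}2^{-i}
\Big(\fint_{B_{2^id}(x)}\big((k-g)^+\big)^p\Big)^{1/p}.$$
\end{lem}

\begin{proof}
We work above the graph, omit $t$, and write $v_R:=v(x,f(x)+R)$. We use
Dahlberg's theory of harmonic measure in Lipschitz domains \cite{D,JK,Ke}. The
gradient of $v$ has nontangential limits a.e., which are nonzero and normal to
the graph. Its nontangential maximal function and the Poisson kernel are
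locally in $L^2$. Finally, for some $q>2$,
\begin{equation}\label{RH}
\Big(\fint_{B_R(x)}|\nabla v(z,f(z))|^q\,dz\Big)^{1/q}\le C\frac{v_R}R.
\end{equation}
The first assertion follows from this and Lemma \ref{compare}.

The functions $v_y$ and $v_e+Cv_y$ are positive and harmonic. In their Martin
representation there is no singular part, because their nontangential maximal
functions are locally integrable for the harmonic measure $\omega^X$. There is
no multiple of $v$ either, because $v_y/v\le C/d$. So they are the Poisson
integrals of their boundary values, and
$$v_y(X)\,(k-\sigma_*(X))=\int(k-g)\,v_y\,d\omega^X.$$
Let $R=2^id$. Let $A_i:=B_R(x)\setminus B_{R/2}(x)$ if $i\ge1$, and
$A_0:=B_d(x)$. The boundary Harnack inequality, applied in each variable, shows
that the Green function satisfies $G(X,Y)\le CR^{2-n}v(X)v(Y)/v_R^2$ for $Y$
near the part of the graph over $A_i$. Hence
$$d\omega^X\le CR^{2-n}\,\frac{v(X)}{v_R^2}\,|\nabla v|\,dz
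\quad\text{over }A_i.$$
Let $1/p+2/q=1$. By H\"older's inequality and \eqref{RH},
$$\int_{A_i}(k-g)^+v_y\,d\omega^X\le C\frac{v(X)}R
\Big(\fint_{B_R(x)}\big((k-g)^+\big)^p\Big)^{1/p}.$$
Since $v(X)/R\le C2^{-i}v_y(X)$, it remains to sum over $i$.
\end{proof}

The free boundary condition enters through the following inequality.

\begin{lem}[Energy inequality]\label{energy}
Let $k\in\R$, $\ell:=(k-\sigma)^+$ and $\ell_\Gamma:=(k-g)^+$. Let
$\varphi\ge0$ be smooth and compactly supported in $X$ and Lipschitz in $t$,
with $\varphi_t=0$ near the free boundary. Then, in the sense of distributions
in $t$,
\begin{multline*}
\frac d{dt}\Big(\int\ell_\Gamma^2\,\varphi(x,f,t)\,dx
+\int u_y\ell^2\varphi\,dX\Big)+2\int u_y|\nabla\ell|^2\varphi\,dX\\
\le\int u_y\ell^2(\Delta\varphi+\varphi_t)\,dX,
\end{multline*}
where the integrals in $dX$ are taken over the open phases.
\end{lem}

\begin{proof}
Apply \eqref{Kato} to $h_1=h(x+se,y+sk,t)$ and $h_2=h$, with $s>0$. The
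differences $u_1-u_2$ and $\chi_1-\chi_2$ never have opposite signs, so
$$(h_1-h_2)^+=(u_1-u_2)^++(\chi_1-\chi_2)^+.$$
As $s\to0$, we have $s^{-1}(u_1-u_2)^+\to(u_e+ku_y)^+=u_y\ell$ in $L^1_{loc}$.
The function $(\chi_1-\chi_2)^+$ is the indicator of
$\{f(x+se,t)-sk<y\le f(x,t)\}$. After division by $s$ it converges weakly to
$\ell_\Gamma\delta_\Gamma$, where $\delta_\Gamma$ is the measure $dx\,dt$ on the
graph. Thus
$$\Delta(u_y\ell)-\p_t(u_y\ell+\ell_\Gamma\delta_\Gamma)\ge0.$$
Since $\sigma$ and $g$ are bounded, we can integrate this inequality over all
levels below $k$. We find that
$$\nu:=\Delta(u_y\ell^2)-\p_t(u_y\ell^2+\ell_\Gamma^2\delta_\Gamma)$$
is a nonnegative measure. In each phase $u_y$ and $u_y\sigma$ are caloric, so
$(\Delta-\p_t)(u_y\Phi(\sigma))=u_y\Phi''(\sigma)|\nabla\sigma|^2$ there.
Hence $\nu=2u_y|\nabla\ell|^2$ in the phases. We discard the rest of $\nu$ and
test with $\varphi$.
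\end{proof}

\section{Harnack inequality and proof of Theorem \ref{T2}}

Fix $(x_0,t_0)$ close to the origin. The rate at which the free boundary
evolves at scale $r$ is measured by
$$\lambda_r(t):=r^{-2}\max_\pm|u(x_0,f(x_0,t)\pm r,t)|.$$
The side on which the maximum is attained (the upper one, in case of equality)
is called \emph{dominant} at time $t$. By \eqref{growth} and Lemma
\ref{compare},
\begin{equation}\label{clock}
cr^{\alpha-2}\le\lambda_r\le Cr^{\beta-2},\qquad
\lambda_{\theta r}\ge c\,\theta^{\alpha-2}\lambda_r\quad(0<\theta<1).
\end{equation}
The \emph{$r$-length} of a set of times is the integral of $\lambda_r$ over it.
No regularity of $\lambda_r$ in $t$ will be needed.

\begin{prop}[Harnack inequality]\label{Harnack}
There exist $\tau,\kappa,\eps_0\in(0,1/2)$ and $\Theta\ge8$ with the following
property. Let $r\le\eps_0$, let $I=(t_1,t_0)$ have $r$-length $3\tau$, and let
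$I'$ be its final subinterval of $r$-length $\tau$. Let
$\omega:=b-a\ge r^\delta/\eps_0$, and assume that for $t\in I$
\begin{align*}
a\le g\le b\quad&\text{a.e.\ in }B_{\Theta r}(x_0),\\
\operatorname{dist}(g,[a,b])\le2\omega\Big(\frac{|x-x_0|}{\Theta r}\Big)^{1/2}
\quad&\text{a.e.\ in }\R^m.
\end{align*}
Then either $g\ge a+\kappa\omega$ a.e.\ in $B_{r/8}(x_0)\times I'$, or
$g\le b-\kappa\omega$ a.e.\ in $B_{r/8}(x_0)\times I'$.
\end{prop}

\begin{proof}
We subtract $a$ from $g$, $\sigma$, $\sigma_*$ and divide by $\omega$, keeping
the same names. Lemmas \ref{Poisson} and \ref{energy} are unaffected. We denote
by $(x,s)$ the point $(x_0+rx,\,f(x_0+rx,t)+rs)$, so that $s$ is the rescaled
signed height above the free boundary. Let $\eps:=C(\eps_0+1/\Theta)$. The
constants $\eps_0$ and $\Theta$ are chosen last, so $\eps$ and $r$ may be assumed
small compared with all the other constants.

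\smallskip
\textit{Step 1: estimates at a fixed time.} Let $|x|<2$, $0<|s|<5$ and
$k\in[0,1]$. By Lemma \ref{compare}, $|\sigma-\sigma_*|\le\eps|s|^\delta$. We
use Lemma \ref{Poisson} together with $(k-g)^+\le k\one_{\{g<k\}}+g^-$. On
$B_R(x)$, the function $g^-$ vanishes if $R\le\Theta/2$, and is at most
$C(R/\Theta)^{1/2}$ otherwise. Therefore
\begin{equation}\label{P1}
k-\sigma_*(x,s)\le Ck\sum_{i\ge0}2^{-i}
\Big(\frac{|\{g<k\}\cap B_{2^i|s|}(x)|}{|B_{2^i|s|}|}\Big)^{1/p}+\eps|s|.
\end{equation}
In particular, suppose that $k\ge\eps$, $|s|\le1$ and
$B_\rho(x)\subset B\subset B_1$, and let $F:=\{g<k\}\cap B$. The terms with
$2^i|s|>\rho$ add up to at most $Ck|s|/\rho$, so
\begin{equation}\label{P2}
k-\sigma(x,s)\le C_1k\Big[\sup_{R\ge|s|}
\Big(\frac{|F\cap B_R(x)|}{|B_R|}\Big)^{1/p}+\frac{|s|^\delta}\rho\Big].
\end{equation}
Taking $k=0$ in \eqref{P1} we get $\sigma_*\ge-5\eps$. We apply the Harnack
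inequality to the nonnegative harmonic functions $v_y$ and
$v_y(\sigma_*+5\eps)$. For every $D\in(0,1)$ we obtain $H(D)\in(0,1)$ such that
\begin{equation}\label{chain}
\sigma(P')\ge H(D)\,\sigma(P)-9\eps
\end{equation}
whenever $P,P'\in\{|x|\le1,\ D\le|s|\le4\}$ lie on the same side. Also,
$\sigma\ge-9\eps$ for $|x|\le1$ and $0<|s|\le4$.

\smallskip
\textit{Step 2: a differential inequality.} By \eqref{ACS}, \eqref{growth} and
Lemma \ref{compare}, for $|x|\le1$ and $0<|s|\le4$,
\begin{equation}\label{weight}
\begin{aligned}
u_y&\le Cr\lambda_r|s|^{\beta-1}&&\text{on both sides,}\\
u_y&\ge cr\lambda_r|s|^{\alpha-1}&&\text{on the dominant side.}
\end{aligned}
\end{equation}
Let $\xi\in C_c^\infty(B_1)$ satisfy $0\le\xi\le1$ and $|D^2\xi|\le N$, with
$N\ge1$. Let $\zeta\in C_c^\infty(-3,3)$ satisfy $0\le\zeta\le1$ and $\zeta=1$
on $[-2,2]$. In Lemma \ref{energy} we take
$$\varphi:=\xi(x)\,\zeta\Big(\frac{y-f(x_0,t)}r\Big).$$
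Then $\varphi=\xi$ for $|s|\le1$, $\varphi=0$ for $|s|\ge4$, and
$|\Delta\varphi|+|\varphi_t|\le CNr^{-2}$ in the original variables. Let
$\ell,\ell_\Gamma$ be as in that lemma, possibly multiplied by a common positive
constant, and set
$$E:=\int\ell_\Gamma^2\xi\,dx+r\iint u_y\ell^2\varphi\,dx\,ds,\qquad
S:=\int_{\operatorname{supp}\xi}\int_{-4}^4|s|^{\beta-1}\ell^2\,ds\,dx.$$
By \eqref{weight} and \eqref{clock}, the second term in $E$ is at most
$Cr^\beta S$.

Let $D\in(0,1)$. Let $\mathcal G$ be a measurable set of times at which $\ell=0$
on $\operatorname{supp}\xi\times\{|s|=D\}$ on the dominant side. At such times
we integrate along vertical segments on that side. Since $\alpha<2$, Lemma
\ref{Poisson} and the Cauchy--Schwarz inequality give
$$\ell_\Gamma(x)^2\le\frac{D^{2-\alpha}}{2-\alpha}
\int_{0<|s|<D}|s|^{\alpha-1}(\p_s\ell)^2\,ds
\quad\text{for a.e.\ }x\in\operatorname{supp}\xi.$$
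We divide the inequality of Lemma \ref{energy} by $r^m$ and use \eqref{weight}.
The result is
\begin{equation}\label{ODE}
E'\le\lambda_r\Big[CNS-cD^{\alpha-2}\one_{\mathcal G}\,(E-Cr^\beta S)^+\Big].
\end{equation}
In all the applications below, $\ell$ and $\ell_\Gamma$ are at most $2$ on the
relevant sets, so $E$ and $S$ are bounded by a constant. Bounds on $E$ are
understood for a.e.\ $t$.

\smallskip
\textit{Step 3: positivity away from the free boundary.} Split $I$ into
consecutive intervals $I_1,I_2,I_3=I'$, each of $r$-length $\tau$. Let
$\mathcal G$ be the set of $t\in I_1$ for which $\sigma\ge1/2$ at the point
$x=0$, $|s|=1$ of the dominant side. Replacing $e$ by $-e$ turns $\sigma$ into
$1-\sigma$, so we may assume that $\mathcal G$ has $r$-length at least $\tau/2$.
We will prove the first alternative.

Let $k:=H(D)/4$, $\ell:=(1-\sigma/k)^+$, and $\xi=1$ on $B_{1/2}$. By
\eqref{chain}, the set $\mathcal G$ is admissible in \eqref{ODE}. Hence, on
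$I_2\cup I_3$,
$$E\le C\big(\exp(-c\tau D^{\alpha-2})+\tau+r^\beta\big)\le C_2\tau,$$
if $D$ and $r$ are small in terms of $\tau$. Here $C_2$ does not depend on
$\tau$. It follows that $|\{g<k/2\}\cap B_{1/2}|\le4C_2\tau$. By \eqref{P2},
$$\frac k2-\sigma(0,\pm s_0)\le
C_1\frac k2\Big[\big(C\tau s_0^{-m}\big)^{1/p}+2s_0^\delta\Big]\le\frac k4,$$
provided that we fix first $s_0$ and then $\tau$ small enough. This also fixes
$D$ and $k$. We now use \eqref{chain} on both sides. For every
$D_*\in(0,s_0)$ there is $k_*\in(0,1)$ such that, if $\eps$ is small,
\begin{equation}\label{inside}
\sigma\ge k_*\quad\text{for }|x|\le1,\ D_*\le|s|\le4,\
\text{a.e.\ }t\in I_2\cup I_3.
\end{equation}

\smallskip
\textit{Step 4: iteration towards the free boundary.} For $j\ge0$ let
$$k_j:=\frac{k_*}4(1+2^{-j}),\quad\rho_j:=\frac18+2^{-j-2},\quad
d_j:=(c_14^{-j})^{1/\delta},\quad\mu_j:=\mu_0Q^{-j}.$$
Let $J_j$ be the final subinterval of $I$ of $r$-length $\tau(1+2^{-j-1})$. We
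will choose $c_1$, $Q$, $\mu_0$ and $D_*$, in this order, so that for a.e.\
$t\in J_j$
\begin{equation}\label{ind}
|\{g<k_j\}\cap B_{\rho_j}|\le\mu_j,\qquad
\sigma\ge k_j\ \text{ in }B_{\rho_j}\times\{d_j\le|s|\le4\}.
\end{equation}

Assume \eqref{ind} for some $j$. Put $F:=\{g<k_j\}\cap B_{\rho_j}$ and
$$k':=\frac{k_j+k_{j+1}}2,\quad\rho':=\frac{\rho_j+\rho_{j+1}}2,\quad
\eta_j:=c_12^{-jp},\quad D_j:=\Big(\frac{\mu_j}{\eta_j|B_1|}\Big)^{1/m}.$$
If $Q$ is large and $\mu_0$ is small, then $D_j\le d_{j+1}$ for all $j$. Let
$x\in B_{\rho'}$ and $|s|\le d_j$, and suppose that
\begin{equation}\label{dens}
|F\cap B_R(x)|\le\eta_j|B_R|\quad\text{for all }R\ge|s|.
\end{equation}
Then \eqref{P2}, with $\rho=2^{-j-4}$, gives
$$k_j-\sigma(x,s)\le C_1k_*\big(c_1^{1/p}+16c_1\big)2^{-j}\le k_*2^{-j-4}
=k_j-k'$$
for $c_1$ small. Condition \eqref{dens} can fail only if $|s|<D_j$ and the
maximal function of $\one_F$ exceeds $\eta_j$ at $x$. The latter happens on a
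set of measure at most $C\mu_j/\eta_j$. Together with \eqref{ind}, this shows
that $\sigma\ge k'$ in $B_{\rho'}\times\{D_j\le|s|\le4\}$, which implies the
second part of \eqref{ind} for $j+1$.

Now take $\ell:=(k'-\sigma)^+/k_*$. Take $\xi$ supported in $B_{\rho'}$ and
equal to $1$ on $B_{\rho_{j+1}}$, with $N=C4^j$. By what we have just proved,
$$S\le C\frac{\mu_j}{\eta_j}D_j^\beta\le CD_j^{m+\beta}\quad\text{on }J_j,$$
and \eqref{ODE} holds with $D=D_j$ and $\mathcal G=J_j$. The set
$J_j\setminus J_{j+1}$ has $r$-length $\tau2^{-j-2}$. So, on $J_{j+1}$,
$$E\le C4^jD_j^{m+\beta}+C\exp\big(-c\tau2^{-j}D_j^{\alpha-2}\big).$$
We estimate the exponential by means of $e^{-z}\le Cz^{-(m+\beta)/(2-\alpha)}$.
Since $\ell_\Gamma\ge2^{-j-4}$ where $g<k_{j+1}$, we obtain
$$|\{g<k_{j+1}\}\cap B_{\rho_{j+1}}|\le C4^jE\le C_3^{\,j+1}\mu_j^{1+\beta/m},$$
with $C_3$ independent of $Q$, $\mu_0$ and $k_*$. The right hand side is at most
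$\mu_{j+1}$ if $Q^{\beta/m}\ge C_3$ and $C_3\mu_0^{\beta/m}\le1/Q$. This
completes the inductive step and fixes $Q$ and $\mu_0$.

It remains to check \eqref{ind} for $j=0$. Its second part follows from
\eqref{inside} if $D_*\le d_0$. For the first part, we use \eqref{ODE} with
$\ell=(1-\sigma/k_*)^+$, $\xi=1$ on $B_{1/2}$, $D=D_*$ and
$\mathcal G=I_2\cup I_3$. By \eqref{inside} we have $S\le CD_*^\beta$. Hence, on
$J_0$,
$$E\le CD_*^\beta+C\exp(-c\tau D_*^{\alpha-2})\le\mu_0/4$$
if $D_*$ is small. Since $\ell_\Gamma\ge1/2$ where $g<k_0$, this is what we
need.

Letting $j\to\infty$ in \eqref{ind}, we conclude that $g\ge\kappa:=k_*/4$ a.e.\
in $B_{1/8}\times I'$.
\end{proof}

We can now finish the proof of the regularity theorem.

\begin{proof}[Proof of Theorem \ref{T2}]
The last assertion is Proposition \ref{corner}, after a translation in time. We
prove the first one. Since $\alpha<2$, by \eqref{clock} we can fix
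$\theta\le1/(8\Theta)$ such that
$$\lambda_{\theta r}\ge3\lambda_r,\qquad\theta^\delta\le1/2.$$
Let $r_j:=\theta^jr_0$ and $\omega_j:=2(1-\kappa)^j$, and let $I^j$ be the
interval of $r_j$-length $3\tau$ which ends at $t_0$. We take $r_0$ so small
that $r_0^\delta\le\eps_0$ and that $I^0$ stays in our neighborhood of the
origin. By \eqref{clock}, this can be done uniformly in $(x_0,t_0)$. Notice that
$\omega_j\ge r_j^\delta/\eps_0$, and that $I^{j+1}$ is contained in the final
subinterval of $I^j$ of $r_j$-length $\tau$.

We claim that there are nested intervals $[a_j,b_j]$ of length $\omega_j$ such
that
\begin{equation}\label{osc}
a_j\le g\le b_j\quad\text{a.e.\ in }B_{\Theta r_j}(x_0)\times I^j.
\end{equation}
Since $f$ is continuous and $g=\p_ef$, such a bound then holds a.e.\ in $x$ for
every $t\in\overline{I^j}$. For $j=0$ we take $[-1,1]$, which contains all the
values of $g$. Assume \eqref{osc} up to the index $j$. If $i<j$ and
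$\Theta r_{i+1}\le|x-x_0|<\Theta r_i$ (with no upper bound when $i=0$), then for
$t\in I^j$
$$\operatorname{dist}(g,[a_j,b_j])\le\omega_i\le2^{j-i}\omega_j
\le2\omega_j\Big(\frac{|x-x_0|}{\Theta r_j}\Big)^{1/2}.$$
So Proposition \ref{Harnack} applies with $r=r_j$. Since
$\Theta r_{j+1}\le r_j/8$, it gives \eqref{osc} for $j+1$.

As $e$ and $(x_0,t_0)$ are arbitrary, \eqref{osc} shows that $f(\cdot,t)$ is
$C^{1,\gamma}$ near the origin, uniformly in $t$, for some $\gamma>0$. Since $f$
is Lipschitz in $t$, each phase is a domain of parabolic class $C^{1,\gamma}$.
By the boundary gradient estimates for the heat equation \cite[Chapter IV]{L},
$\nabla u$ is H\"older continuous in $(X,t)$ up to the free boundary from each
side. The Hopf lemma in $C^{1,\gamma}$ domains gives $|v|\ge cd$. Hence
$u_y\ge c$ in each phase, by \eqref{ACS} and Lemma \ref{compare}. Finally,
\eqref{S} now yields
$$f_t=-(1+|\nabla_xf|^2)\big(u_y(x,f+0,t)-u_y(x,f-0,t)\big),$$
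so $f_t$ is H\"older continuous as well. After decreasing $\gamma$, we have
$f\in C^{1,\gamma}$ in $(x,t)$.
\end{proof}

\end{document}
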